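\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Global Stability for Holomorphic Foliations beyond K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the periodic orbit conjecture for holomorphic foliations: there is a compact complex manifold of dimension $12$ foliated by elliptic curves of unbounded area. So the K\"ahler hypothesis cannot be dropped from Pereira's global stability theorem, even if all leaves are assumed compact. We replace it by a weaker condition, which is necessary and sufficient. We also show that the transversely holomorphic version of the conjecture fails already in complex codimension two.
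\end{abstract}

\maketitle

\section{Introduction}

All foliations in this paper are non-singular. Call a foliation of a compact connected manifold \emph{stable} if each of its leaves is compact and has finite holonomy group. Two classical questions ask when this happens.

The first is whether a single compact leaf with finite holonomy is enough. Brunella [Br] proved that it is for transversely holomorphic foliations of complex codimension one. Pereira [Pe] proved that it is for holomorphic foliations of any codimension on compact K\"ahler manifolds. Some hypothesis is needed: an example of Kato, described in [Iv2, Example 6.2], has both rational and non-compact leaves.

The second is the \emph{periodic orbit conjecture}, according to which a foliation of a compact manifold with all leaves compact is stable. By Epstein [Ep] this amounts to saying that the volume of the leaves is bounded, or that the leaf space is Hausdorff. Real counterexamples were given by Sullivan and Thurston [Su] and by Epstein and Vogt [EV]. For holomorphic foliations the conjecture holds on K\"ahler manifolds [EMS, Ho], and M\"uller's unstable example (see [Ho]) lives on a non-compact manifold. The case of compact complex manifolds has remained open; see the recent papers of Rib\'on [Ri1, Ri2], who finds stable invariant subvarieties of dimension larger than that of the leaves. Our main result settles it.

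\begin{theorem}
There are a compact connected complex manifold $M$ of dimension $12$, a holomorphic foliation by curves $\F$ on $M$ and a smooth invariant hypersurface $Y\subset M$ such that:
\begin{enumerate}
\item every leaf is compact, and isomorphic to the Fermat cubic;
\item the leaves outside $Y$ have trivial holonomy, and those in $Y$ have infinite holonomy;
\item the area of the leaves is unbounded, and the leaf space is not Hausdorff.
\end{enumerate}
\end{theorem}

Taking products we get counterexamples with leaves of any dimension $d\ge1$ and of any codimension $q\geq 11$.

The starting idea is Thurston's: the velocity of a very large loop in a Heisenberg group can be almost central. The obstacle in the holomorphic case is that a Heisenberg group contains no compact complex curve. We use a meromorphic curve instead, and absorb its poles by enlarging the group with $SO(3,\C)$.

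The next result says exactly what is needed in place of the K\"ahler form.

\begin{theorem}
Let $\F$ be a holomorphic foliation of dimension $d$ on a compact connected complex manifold $M$, having a compact leaf with finite holonomy. The following are equivalent.
\begin{enumerate}
\item[(a)] $\F$ is stable.
\item[(b)] There is a smooth real $(d,d)$-form $\Phi$, positive on the leaves, such that $\ddb\Phi\le0$ on every complex $(d+1)$-plane containing $T\F$.
\item[(c)] There is such a form with $\ddb\Phi=0$ on these planes.
\end{enumerate}
\end{theorem}

\begin{corollary}
Pereira's theorem and the periodic orbit conjecture hold for holomorphic foliations of dimension $d$ on every compact connected Hermitian manifold $(M,\omega)$ with $\ddb(\omega^d)\le0$. This covers curves on pluriclosed manifolds and codimension two on astheno-K\"ahler manifolds.
\end{corollary}

The implication (b)$\Rightarrow$(a) combines the argument of [Pe] with the minimum principle, which Ivashkovich [Iv1] used in the same way on cycle spaces; see also [Ba] and, for foliations by curves, [Iv2]. The converse is a $\partial\bar\partial$-analogue of a theorem of Rummler [Ru]. It would be false if the inequality were required on all planes [Iv2, Example 6.3].

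Finally we show that Brunella's theorem fails in the first possible codimension, in two different ways.

\begin{theorem}
\textup{(i)} There is a holomorphic foliation by curves on a compact complex threefold having a dense open set of leaves isomorphic to $\Pp^1$, and a leaf isomorphic to $\C$.

\textup{(ii)} There is a transversely holomorphic foliation of complex codimension two on a compact real $5$-manifold whose leaves are circles of unbounded length.
\end{theorem}

The preprint [MS] contests an example proposed in [Br], and claims that Pereira's theorem holds on all compact complex manifolds. Theorems 1 and 3(i) contradict this claim. We do not decide the periodic orbit conjecture for holomorphic foliations of codimension $2\le q\le10$.

\section{A Group with a Compact Quotient}

Let $V=\C^3$, with basis $e_1,e_2,e_3$ and symmetric bilinear form
$$\ip uv=u_2v_2-u_1v_3-u_3v_1 .$$
Let $G$ be the manifold $V\times V\times\C\times SO(V)$ with the product
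$$(x,y,z,r)(x',y',z',r')=\bigl(x+rx',\ y+ry',\ z+z'+\ip x{ry'}-\ip y{rx'},\ rr'\bigr).$$
It is the semidirect product of a $7$-dimensional Heisenberg group and $SO(3,\C)$, so it is a connected complex Lie group of dimension $10$. The subgroup $Z=\{(0,0,z,1)\}$ is central. For $\gamma=(x,y,z,r)$ and $\gamma'=(x',y',z',r')$ we have
\begin{align}
\gamma^{-1}\gamma'&=\bigl(r^{-1}(x'-x),\ r^{-1}(y'-y),\ z'-z-\ip x{y'}+\ip y{x'},\ r^{-1}r'\bigr),\label{quot}\\
\gamma^{-1}d\gamma&=\bigl(r^{-1}dx,\ r^{-1}dy,\ dz-\ip x{dy}+\ip y{dx},\ r^{-1}dr\bigr).\label{mc}
\end{align}

Put $K=\Q(e^{2\pi i/3})$ and $\mathfrak o=\Z[e^{2\pi i/3}]$.

\begin{lemma}
There is a discrete subgroup $\Gamma\subset G$ such that $P=\Gamma\backslash G$ is compact and every orbit of $Z$ in $P$ is isomorphic to $\C/\mathfrak o$.
\end{lemma}

\begin{proof}
Choose a basis of $V$ in which the quadratic form is $u_1^2+u_2^2+7u_3^2$, and let $\Lambda$ be its $\mathfrak o$-span. The form is anisotropic over $\Q_7$, because $-1$ is not a square modulo $7$. Since $-3$ is a square modulo $7$, the field $K$ embeds in $\Q_7$, so the form is anisotropic over $K$.

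By the compactness criterion of Borel--Harish-Chandra and Mostow--Tamagawa [BHC, MT], the integral special orthogonal group of an anisotropic form over an imaginary quadratic field is discrete and cocompact in the complex one. Thus $SO(\Lambda)\backslash SO(V)$ is compact.

Take $\Gamma=\Lambda\times\Lambda\times\mathfrak o\times SO(\Lambda)$, which is a discrete subgroup since $\ip\Lambda\Lambda\subset\mathfrak o$. Multiplying on the left by elements of $\Gamma$ we can bring first $r$, then $(x,y)$, and finally $z$ into fixed compact sets. Hence $P$ is compact. As $Z$ is central, the stabilizer in $Z$ of every point of $P$ is $\Gamma\cap Z=\mathfrak o$.
\end{proof}

For $t\in\C^*$ let $D_t=\operatorname{diag}(t,1,t^{-1})\in SO(V)$ and
$$\delta_t(x,y,z,r)=\bigl(t^{-1}D_tx,\ t^{-1}D_ty,\ t^{-2}z,\ D_trD_t^{-1}\bigr).$$
This is an automorphism of $G$, being conjugation by $D_t$ followed by a dilation of the Heisenberg group. We also write $\delta_t$ for the induced automorphism of the Lie algebra. Let
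$$Q=\{(x,y,0,r)\in G:\ x,\,y,\,re_1\in\C e_1\}.$$

\begin{lemma}
\textup{(i)} The map $(t,\gamma)\mapsto\delta_t(\gamma)$ extends to a holomorphic map $\C\times Q\to G$.

\textup{(ii)} If $(x,y,z,A)$ is in the Lie algebra of $G$ and $x,y\in e_1^\perp$, then $t^2\delta_t(x,y,z,A)$ is a polynomial in $t$ with constant term $(0,0,z,0)$.
\end{lemma}

\begin{proof}
We have $t^{-1}D_t=\operatorname{diag}(1,t^{-1},t^{-2})$, and conjugation by $D_t$ multiplies the $(j,k)$ entry of a matrix by $t^{k-j}$. Note that $e_1^\perp=\C e_1+\C e_2$. An element of $SO(V)$ preserving $\C e_1$ also preserves $e_1^\perp$, so it is upper triangular. This gives (i). In (ii) we have $x_3=y_3=0$, and $A_{31}=-\ip{Ae_1}{e_1}=0$. So $z$ is the only entry which gets multiplied by $t^{-2}$, and all the others get multiplied by powers $t^k$ with $k\geq-1$.
\end{proof}

\section{A Lemma about the Fermat Cubic}

Let $B\simeq\C/\mathfrak o$ be the projective closure of the curve $f^3+g^3=1$. On $B$ we have $f^2df+g^2dg=0$, and so
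$$\eta=g\,df-f\,dg=\frac{df}{g^2}=-\frac{dg}{f^2}$$
is a holomorphic $1$-form without zeros.

\begin{lemma}
There are an open cover $B=U_0\cup U_1$ and holomorphic maps $\gamma_j=(x_j,y_j,z_j,r_j):U_j\to G$ such that:
\begin{enumerate}
\item[(i)] $\gamma_0^{-1}\gamma_1$ takes values in $Q$ on $U_0\cap U_1$;
\item[(ii)] the first two components of $\gamma_j^{-1}d\gamma_j$ take values in $e_1^\perp$, and the third one is $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the rational functions
$$w=\frac{f^2(3+2g^3)}{g^4},\qquad \alpha=\frac3g-g^2,\qquad \beta=-\frac{f^5}{g^3}.$$
Using $f^2df=-g^2dg$ and $f^3=1-g^3$ we find
\begin{equation}\label{prim}
d\alpha=-\frac{3+2g^3}{g^2}\,dg=w\,df,\qquad
d\beta=\frac{f^2(5g^3+3f^3)}{g^4}\,dg=w\,dg .
\end{equation}
At the three points where $g=0$, the functions $w,\alpha,\beta$ have poles of orders $4,1,3$. At the three points at infinity they have poles of orders $1,2,2$, while $f$ and $g$ have simple poles. There are no other poles. Put
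$$U_0=\{w\ne\infty\},\qquad U_1=\{w\neq0\},\qquad \nu=(1,w,w^2/2).$$
Then $\ip\nu\nu=0$ and $\ip{d\nu}\nu=0$. The matrices
$$r_0=\begin{pmatrix}1&0&0\\ w&1&0\\ w^2/2&w&1\end{pmatrix},\qquad
r_1=\begin{pmatrix}2/w^2&-2/w&1\\ 2/w&-1&0\\ 1&0&0\end{pmatrix}$$
define holomorphic maps $r_j:U_j\to SO(V)$, with $r_0e_1=\nu$ and $r_1e_1=2\nu/w^2$.

On $U_0$ we take
$$x_0=(0,f,\alpha),\qquad y_0=(0,g,\beta),\qquad z_0=0.$$
These are holomorphic there. By \eqref{prim},
\begin{equation}\label{hor}
\ip{dx_0}\nu=\ip{dy_0}\nu=0 .
\end{equation}
Moreover $-\ip{x_0}{dy_0}+\ip{y_0}{dx_0}=\eta$. In view of \eqref{mc}, this proves (ii) for $\gamma_0$.

On $U_1$ we put $\lambda=-2\alpha/w^2$, $\mu=-2\beta/w^2$ and take
\begin{align*}
x_1&=x_0+\lambda\nu=\Bigl(\lambda,\ \frac{3-7g^3}{f^2(3+2g^3)},\ 0\Bigr),\\
y_1&=y_0+\mu\nu=\Bigl(\mu,\ \frac{5g}{3+2g^3},\ 0\Bigr),\\
z_1&=\mu\ip{x_0}\nu-\lambda\ip{y_0}\nu=\frac{2(\alpha g-\beta f)}w=\frac{2g(1+g^3)}{f^2(3+2g^3)} .
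\end{align*}
The first expression in each line is holomorphic on $U_0\cap U_1$, and the last one is holomorphic at the six poles of $w$. So $\gamma_1$ is holomorphic on $U_1$. Formula \eqref{quot} gives
$$\gamma_0^{-1}\gamma_1=(\lambda e_1,\ \mu e_1,\ 0,\ r_0^{-1}r_1)\in Q,$$
which is (i).

It is enough to check (ii) for $\gamma_1$ on the dense set $U_0\cap U_1$. There $\ip{dx_1}\nu=\ip{dy_1}\nu=0$, by \eqref{hor} and $\ip\nu\nu=\ip{d\nu}\nu=0$. Expanding, and using the same relations,
$$dz_1-\ip{x_1}{dy_1}+\ip{y_1}{dx_1}=\eta+2\mu\ip{dx_0}\nu-2\lambda\ip{dy_0}\nu=\eta .\qedhere$$
\end{proof}

\section{Proof of Theorem 1}

We construct $M$ as a holomorphic fibre bundle over $B\times\Pp^1$ with fibre $P$, on which $G$ acts from the right. Let $t$ be the affine coordinate of $\Pp^1$ and consider the three pieces
$$M_\infty=B\times(\Pp^1\setminus\{0\})\times P,\qquad M_j=U_j\times\C\times P\quad(j=0,1).$$
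For $b\in U_j$ and $t\in\C^*$ identify
\begin{equation}\label{glue}
(b,t,p)\in M_\infty\quad\text{with}\quad\bigl(b,\ t,\ p\cdot\delta_t(\gamma_j(b))\bigr)\in M_j .
\end{equation}
The resulting transition function from $M_0$ to $M_1$ is $\delta_t(\gamma_0^{-1}\gamma_1)$. By Lemmas 3(i) and 2(i) it extends to a holomorphic map $(U_0\cap U_1)\times\C\to G$, and we use this extension to glue $M_0$ to $M_1$. We obtain a fibre bundle $\pi:M\to B\times\Pp^1$ with compact connected base and fibre. Thus $M$ is a compact connected complex manifold of dimension $12$. Let $Y=\{t=0\}=M\setminus M_\infty$.

Let $\xi$ be the vector field on $B$ with $\eta(\xi)=1$, and let $v$ be the vector field $(\xi,0,0)$ on $M_\infty$. Regard the elements of the Lie algebra of $G$ as left-invariant vector fields, and hence as vector fields on $P$. Differentiating \eqref{glue} we see that, in the piece $M_j$,
$$t^2v=\Bigl(t^2\xi,\ 0,\ t^2\delta_t\bigl((\gamma_j^{-1}d\gamma_j)(\xi)\bigr)\Bigr).$$
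By Lemmas 3(ii) and 2(ii) the right-hand side extends holomorphically across $t=0$, where it equals the generator of the action of $Z$ on $P$. This generator vanishes nowhere. Therefore $v$ on $\{t\ne0\}$ and $t^2v$ on $\{t\neq\infty\}$ define a non-singular holomorphic foliation by curves $\F$ on $M$.

The leaves outside $Y$ are the curves $B\times\{t\}\times\{p\}$ of $M_\infty$, and have trivial holonomy. The leaves in $Y$ are the orbits of $Z$ in the fibres of $\pi$. By Lemma 1 they are isomorphic to $\C/\mathfrak o\simeq B$. So all leaves are compact.

A leaf $L\subset Y$ projects to a single point of $B$. Every neighbourhood of $L$ meets leaves outside $Y$, and these project onto $B$. So $L$ does not have arbitrarily small saturated neighbourhoods, and by Reeb's local stability theorem [Ca-LN] its holonomy group is infinite.

Fix a Hermitian metric on $M$. On the compact set $\{|t|\le1\}$ the norm of $t^2v$ lies between two positive constants. Hence the area of $B\times\{t\}\times\{p\}$ is comparable to $|t|^{-4}$ as $t\to0$.

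Finally, take leaves $L_n=B\times\{t_n\}\times\{p\}$ with $t_n\to0$, and two points $b\neq b'$ of $B$. Along a subsequence, the points of $L_n$ over $b$ and over $b'$ converge to points of two different leaves in $Y$. So the leaf space is not Hausdorff. \qed

\begin{remark}
Holmann showed that a counterexample cannot be generated by a global holomorphic vector field (see [Ho, Ri1]). Here $T\F\simeq\mathcal O_M(-2Y)$.
\end{remark}

\section{The Leaf Volume Function}

Let $\F$ be a holomorphic foliation of dimension $d$ and codimension $q$ on a compact complex manifold $M$. Following [Br] and [Pe], denote by $\Omega$ the union of the compact leaves with finite holonomy, and by $n(p)$ the order of the holonomy group of the leaf $L_p$ through $p\in\Omega$. For a real $(d,d)$-form $\Phi$ which is positive on the leaves, set
$$T_\Phi(p)=n(p)\int_{L_p}\Phi,\qquad p\in\Omega .$$

We use the local stability theorem in the following form. Each leaf in $\Omega$ has a saturated neighbourhood $W\subset\Omega$, a finite unramified covering $\widetilde W\to W$ and a proper holomorphic submersion $\rho$ from $\widetilde W$ onto a domain of $\C^q$, whose fibres are the holonomy coverings of the leaves in $W$. On $\widetilde W$ we have $T_\Phi=(\rho_*\Phi)\circ\rho$, where $\rho_*$ is integration along the fibres. In particular $\Omega$ is open and $T_\Phi$ is smooth.

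The next lemma is what the argument of [Pe, \S4] gives when $T_\Phi$ is not assumed to be locally constant.

\begin{lemma}
For every $c>0$ the set $\{p\in\Omega: T_\Phi(p)\le c\}$ is compact.
\end{lemma}

\begin{proof}
It suffices to show that any point $p$ in the closure of the saturated open set $A=\{T_\Phi<c+1\}$ belongs to $\Omega$. Cover $M$ by finitely many foliated charts whose plaques have $\Phi$-volume bounded away from zero. There is then an integer $m$ such that each leaf in $A$ has at most $m$ plaques in each chart. The union of the leaves with more than $m$ plaques in a given chart is open. So $L_p$ also has at most $m$ plaques in each chart, and is compact.

Let $\Sigma$ be a transversal through $p$ in one of the charts, and let $h$ belong to the holonomy group of $L_p$. Choose a connected neighbourhood $\Sigma'\subset\Sigma$ of $p$ on which $h,h^2,\dots,h^{m!}$ are defined. For $z\in A\cap\Sigma'$ two of the points $z,h(z),\dots,h^m(z)$ coincide, whence $h^{m!}(z)=z$. Since $A\cap\Sigma'$ is open and non-empty, $h^{m!}$ is the identity. A subgroup of $\operatorname{Diff}(\C^q,0)$ of finite exponent is finite [Pe, Lemma 2], so $p\in\Omega$.
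\end{proof}

\section{Proof of Theorem 2}

It is clear that (c) implies (b). Assume (b), and let $\Omega_0$ be a connected component of the non-empty set $\Omega$. The value of $\rho_*(\ddb\Phi)$ on a complex line involves only the values of $\ddb\Phi$ on planes containing $T\F$. Hence
$$\ddb\,\rho_*\Phi=\rho_*(\ddb\Phi)\le0,$$
and $T_\Phi$ is plurisuperharmonic. By Lemma 4 it attains its minimum on $\Omega_0$, so it is constant there. By Lemma 4 again, $\Omega_0$ is compact. Being also open, it is all of $M$. This proves (a).

Now assume (a). Take a Hermitian form $\omega$ on $M$ and put $\Phi_0=\omega^d/T_{\omega^d}$, so that $\rho_*\Phi_0=1$ on each $\widetilde W$. Write $\rho=(z_1,\dots,z_q)$. On the $(d+1)$-planes containing $T\F$ we have
$$\ddb\Phi_0=\sum_{j,k} i\,dz_j\wedge d\bar z_k\wedge\Theta_{jk}$$
for unique forms $\Theta_{jk}$ of top degree on the fibres of $\rho$. Their integrals over the fibres vanish, because $\rho_*(\ddb\Phi_0)=\ddb 1=0$.

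We use a theorem of Gauduchon [Ga]. On a compact connected Hermitian manifold of dimension $d$, the elliptic operator $u\mapsto\ddb(u\,\omega^{d-1})$ has as image the top forms of integral zero, and its kernel is spanned by a positive function. So on each fibre there are unique functions $u_{jk}$ with
$$\ddb(u_{jk}\,\omega^{d-1})=\Theta_{jk},\qquad\int u_{jk}\,\omega^d=0 .$$
They are smooth on $\widetilde W$, as the operators vary smoothly and have kernels of constant dimension. Changes of transverse coordinates have Jacobian matrices which are constant along the fibres. Thus, by uniqueness, the forms $\theta=\sum u_{jk}\,i\,dz_j\wedge d\bar z_k$ are real and patch together to a form on $M$. The form
$$\Phi=\Phi_0-\theta\wedge\omega^{d-1}$$
agrees with $\Phi_0$ on the leaves and satisfies (c). \qed

\medskip
For the Corollary take $\Phi=\omega^d$. If all leaves are compact, then Theorem 2 applies because leaves without holonomy always exist [Go, p.~96].

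\section{Proof of Theorem 3}

(i) We use a cyclic quotient of a domain in the flag threefold $X$. Such quotients are well known (see [KLP]), but the verification is short. View $X$ as the projectivized set of matrices $E=(p_jl_k)$ of rank one and trace zero, where $p,l\in\C^3$. Let $\sigma$ be conjugation by $\operatorname{diag}(2,1,1/2)$, and let $E^+,E^-$ be the strictly upper and strictly lower triangular parts of $E$.

Since $E$ is nilpotent and non-zero, $E^+$ and $E^-$ do not both vanish. So $\varphi=\|E^+\|/\|E^-\|$ is a continuous map $X\to[0,\infty]$, and it is proper as a map from $U=\{0<\varphi<\infty\}$ to $(0,\infty)$. Moreover $4\varphi\le\varphi\circ\sigma\le16\varphi$. Therefore $\sigma$ generates a free and properly discontinuous action on $U$ with compact quotient. The fibres of the equivariant submersion $E\mapsto[p]\in\Pp^2$ define a foliation of $U/\langle\sigma\rangle$.

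Suppose $p_1p_3\ne0$. If $E^+=0$, then $l_2=l_3=0$, and the trace condition gives $l_1=0$, which is impossible. The same goes for $E^-$. So the whole fibre over $[p]$ lies in $U$. No non-trivial power of $\sigma$ fixes $[p]$, and we get a leaf isomorphic to $\Pp^1$.

For $p=(0,1,1)$ we have $l=(l_1,l_2,-l_2)$, and $E\in U$ exactly when $l_2\neq0$. Again no non-trivial power of $\sigma$ fixes $[p]$, so this leaf is isomorphic to $\C$.

\medskip
(ii) The foliation below is a variant of Thurston's example [Su]; the point is that it has a transverse complex structure. Let $N=\C\times\R$ be the real Heisenberg group, acting on $\C^2$ by
$$(a,s)\cdot(u,v)=(u+a,\ v+2i\bar au+i|a|^2+s).$$
The action is simply transitive on each level set of $h=|u|^2-\operatorname{Im}v$. It extends to $\Pp^2$, in which we embed $\C^2$ by $(u,v)\mapsto[1:u:v]$. The subgroup $N_\Z=\Z[i]\times\Z$ is a cocompact lattice. Define an equivariant map $\psi:N\times\C\to\Pp^2$ by
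$$\psi(n,t)=n\cdot[t:1:0]=\bigl[\,t:1+at:2i\bar a+(i|a|^2+s)t\,\bigr],\qquad n=(a,s).$$
In the chart where the middle coordinate is $1$, its differential at $a=s=0$ is $(dt-t^2da,\ 2i\,d\bar a+t\,ds)$, which is surjective. So $\psi$ is a submersion. Its fibres define a transversely holomorphic foliation of complex codimension two on $W_1=(N_\Z\backslash N)\times\C$.

For $t=0$ the fibres are the cosets of the centre of $N$, and give circles in $W_1$. For $t\ne0$ we have $h(\psi(n,t))=|t|^{-2}$, and
$$(n,t)\longmapsto\bigl(\psi(n,t),\ t/|t|\bigr)$$
is an equivariant diffeomorphism from $N\times\C^*$ onto $\{h>0\}\times S^1$. It sends the fibres of $\psi$ to the circles $\{\mathrm{pt}\}\times S^1$.

The fibre coordinate $e^{2\pi iv}$ identifies $N_\Z\backslash\C^2$ with the complement of the zero section in a holomorphic line bundle $\mathcal L$ over $\C/\Z[i]$, on which $e^{2\pi h}$ is a Hermitian norm. Glue $W_1$ to $\mathcal L\times S^1$ by the diffeomorphism above. The function $h=|t|^{-2}$ extends to a continuous map from the resulting space to $[-\infty,\infty]$, so this space is a Hausdorff $5$-manifold. It is the union of the compact sets $\{|t|\le1\}$ and $\{h\le1\}$. The foliation extends by the circles $\{\mathrm{pt}\}\times S^1$, and the transverse complex structures agree.

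Along the leaf through $(0,0,t_0)$, with $t_0\neq0$, we have $|t|=|t_0|$ and $a=1/t_0-1/t$. Its projection to $\C/\Z[i]$ is thus a closed curve of length $2\pi/|t_0|$, and the length of the leaf tends to infinity as $t_0\to0$. \qed

\end{document}
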